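\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\RM}{\operatorname{RM}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Maj}{\operatorname{Maj}}
\title{Exact asymptotics for polynomial threshold functions\\ of every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the number of polynomial threshold functions of degree $d$
on the $n$-dimensional cube is asymptotic to Cover's upper bound,
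uniformly over $1\le d\le n$. This settles Anthony's enumeration
conjecture in full. The main step is to show that, for $2\le d<n/2$, a
random square submatrix of the generator matrix of the Reed--Muller code
has the limiting corank distribution of a uniformly random binary matrix.
Its $2$-adic cokernel follows the Cohen--Lenstra law, and it is
non-singular over the reals with probability tending to one. The proof
uses entropy bounds for unbalanced codewords, a recursive estimate for
expected rank, and a basis-exchange argument that passes from $\F_2$
to $\R$.
\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}

\subsection{Definitions and main results}

Put $V=\{0,1\}^n$, $N=2^n$ and $m=m_{n,d}=\sum_{j\le d}\binom nj$. Let
$T_{n,d}$ count the functions $V\to\{-1,1\}$ that agree in sign, at every
vertex, with some real polynomial of degree at most $d$. Let $A$ be the
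$m\times N$ integer matrix whose column $A_x$ lists the values at $x$ of
the multilinear monomials of degree at most $d$. We write $A_S$ for the
submatrix with columns in $S\subseteq V$. The hyperplanes $A_x^\perp$ cut
$\R^m$ into exactly $T_{n,d}$ chambers, so Cover's bound~\cite{Cover} gives
\[
 T_{n,d}\le Q_{n,d}:=2\sum_{i=0}^{m-1}\binom{N-1}{i}.
\]
Equality would hold if the columns were in general position. The
enumeration conjecture, which Baldi and
Vershynin~\cite[Conjecture~8.2]{BV} take from work of Anthony, asserts
that asymptotic equality holds for every degree. Our first result proves it.

\begin{theorem}[The enumeration conjecture]\label{thm:count}
As $n\to\infty$, uniformly over $1\le d\le n$,
\[
 T_{n,d}=(1-o(1))\,Q_{n,d}.
\]
\end{theorem}

The case $d=1$ is due to Xie~\cite[Theorem~1]{Xie} and the case
$d\ge n/2$ to Anthony~\cite[Theorem~1]{Central}. We quote these two
results and prove all the cases between them. With $\alpha=m/N$, the
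theorem reads
\[
 T_{n,d}\sim\frac{2\alpha(1-\alpha)}{1-2\alpha}\binom Nm
 \qquad(d<(n-1)/2).
\]
At the single degree $d=(n-1)/2$ it reads $T_{n,d}\sim2^{N-1}$. This is
the part of the Wang--Williams conjecture~\cite{WW} left open
in~\cite{Central}.

The count rests on two results about random sets of columns. Write $\Z_2$
for the $2$-adic integers and $G_S=\Z_2^S/A_S^{\mathrm T}\Z_2^m$. The
Cohen--Lenstra law with parameter $u\ge0$ is the probability distribution
on finite abelian $2$-groups given by
\[
 P_u(G)=\frac{1}{|G|^u|\operatorname{Aut}G|}\prod_{i>u}(1-2^{-i}).
\]

\begin{theorem}[Random submatrices at the full dimension]\label{thm:cok}
Fix an integer $u\ge0$ and a finite abelian $2$-group $G$. If $S$ is a
uniformly chosen $(m-u)$-element subset of $V$, then
$\Pr(G_S\cong G)\to P_u(G)$, uniformly over $2\le d<n/2$.

In particular, $m$ distinct random columns of $A$ are independent over
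$\R$ with probability tending to one. They are independent over $\F_2$
with probability tending to $\prod_{i\ge1}(1-2^{-i})=0.2887\ldots$.
\end{theorem}

Thus a word of the Reed--Muller code $\RM(n,d)$ is determined by $m+O(1)$
randomly placed values, where the $O(1)$ is bounded in probability. Also,
$m$ columns sampled \emph{with} replacement are independent over $\R$ with
probability tending to one precisely when $m^2/N\to0$. This answers the
question about growing degrees in~\cite[Section~6]{Log}, which comes from
Luh~\cite{Luh}.

\begin{theorem}[Further vectors in a random hyperplane]\label{thm:span}
For every $\eps>0$ there are $K$ and $n_0$ such that, for $n\ge n_0$ and
$2\le d<n/2$, the real span of $m-1$ distinct random columns of $A$
contains at most $K$ further columns with probability at least $1-\eps$.
\end{theorem}

\subsection{Related work and proof strategy}

The leading term of $\log T_{n,d}$ was found by Zuev~\cite{Zuev} for $d=1$
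and by Baldi and Vershynin~\cite{BV} for fixed $d$. Our starting point is
Anthony's paper~\cite{Log}, which proves $\log T_{n,d}\sim\log Q_{n,d}$
for all degrees and asks for Theorem~\ref{thm:count}. It determines
$T_{n,d}$ within a factor $2^{O(n^2)}$ for $d\le10^{-4}n$, and within a
factor $2^{O(N\log n/n)}$ just below the centre. Luh~\cite{Luh} proved
real non-singularity at fixed degree. Over $\F_2$, the rank of $m$ random
columns was shown to be $(1-o(1))m$ at constant rate by Kudekar et
al.~\cite{KKM}, and at small linear degree by Sberlo and
Shpilka~\cite{SS} and Bhandari et al.~\cite{BHSS}.

Section~\ref{sec:fields} reduces Theorems~\ref{thm:cok}
and~\ref{thm:span} to two binary statements. The polynomials vanishing on
about $m$ random points must all be balanced, and the dependencies among
these points must all be long. The reduction uses the Aldous--Hoover
representation and Wood's universality theorem~\cite{Wood}. If a random
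hyperplane contained many columns, a basis for it would behave like a
square matrix, and would have more $2$-torsion than an $m\times(m-1)$
matrix can have.

The binary statements are proved separately in three ranges. For
$d\le10^{-4}n$ they follow quickly from estimates in~\cite{Log}. For
larger degrees we suppose that an unbalanced polynomial vanishes on the
sample. Such a polynomial must have large entropy, since the sample is
nearly uniform. On the other hand, its values on a subspace can be
predicted by a majority vote among polynomials of lower degree. This
adapts an idea of Kaufman, Lovett and Porat~\cite{KLP}, with differences
of conditionally independent copies in place of derivatives.
Sections~\ref{sec:low} and~\ref{sec:central} turn the conflict into a
contradiction. Section~\ref{sec:deduction} counts the chambers by broken
circuits. Two supporting estimates are proved in the appendices.

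Entropies $H$ and relative entropies $\KL$ use natural logarithms, and $h$
is the binary entropy function. A conditional relative entropy is averaged
over the conditioning variable. The letters $c,C$ denote positive
constants that may change from line to line.

\section{Evaluation vectors over two fields}\label{sec:fields}

\subsection{Words, dependencies and regular sequences}

Identify $V$ with $\F_2^n$. A \emph{word} is an element of $\RM(n,d)$, the
row space of $A$ over $\F_2$. Its \emph{weight} is its number of non-zero
values. A \emph{dependency} is a non-empty set of vertices whose columns
sum to zero over $\F_2$. We use the following standard facts. Non-zero
words have weight at least $2^{n-d}$. A word is determined by its values
on a Hamming ball of radius $d$. The dependencies are the supports of the
non-zero words of the dual code $\RM(n,n-d-1)$, so each has at least
$2^{d+1}$ elements.

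Limits are taken along sequences of pairs $(n,d)$ with $n\to\infty$. Call
a sequence with $2\le d<n/2$ \emph{regular} if it has these two properties.
\begin{enumerate}
\item[(R1)] For each fixed $k$, with probability $1-o(1)$, every non-zero
word vanishing on a uniform $(m-k)$-element set has weight
$(\frac12+o(1))(N-m)$.
\item[(R2)] For some constant $\eta_0>0$, a uniform $(m+1)$-element set
contains a dependency of size at most $\eta_0m$ with probability
$O(N^{-3})$.
\end{enumerate}

\begin{theorem}[The binary estimates]\label{thm:regular}
A sequence with $2\le d<n/2$ is regular if $d\le10^{-4}n$, or if
$d/n\to\gamma\in(0,1/2)$, or if $d/n\to1/2$.
\end{theorem}

We prove this in Sections~\ref{sec:low} and~\ref{sec:central}. Every
sequence has a subsequence of one of these kinds, so it suffices to prove
Theorems~\ref{thm:count}--\ref{thm:span} along regular sequences. We fix
one for the rest of this section.

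\begin{lemma}\label{lem:binary}
Order $V$ at random, and let $S_r$ consist of the first $r$ vertices.
Fix $k\ge1$.
\begin{enumerate}
\item[(i)] $S_{m-k}$ contains a dependency with probability at most
$2^{-k}/\eta_0+o(1)$.
\item[(ii)] Outside an event of probability $o(1)$, if $S_{m-k}$ contains
no dependency, then the following holds conditionally on $S_{m-k}$. The
images of any fixed number of later columns in
$\F_2^m/\operatorname{span}A_{S_{m-k}}\cong\F_2^k$ are asymptotically
independent and uniform.
\item[(iii)] With probability $1-o(1)$, every dependency in $S_{m-1}$ has
size $(\frac12+o(1))m$.
\end{enumerate}
\end{lemma}

\begin{proof}
The characters of the quotient correspond to the words vanishing on
$S_{m-k}$. By (R1), each non-trivial character has mean $o(1)$ at a later
column. This proves (ii). Whatever the rank, it also shows that the next
column lies in the span with probability at most $2^{-k}+o(1)$. If
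$S_{m-k+1}$ contains a dependency of size at least $\eta_0m$, then by
symmetry its last column is in the span of the others with probability at
least $\eta_0$. Together with (R2), this proves (i).

If $S_{m-1}$ contains a dependency, choose one uniformly and call it $g$.
By symmetry, the proportion of the last $k-1$ vertices that lie in $g$
differs from $|g|/m$ by $O(k^{-1/2})$ in mean. In the situation of (ii),
the dependencies correspond to the relations among $k-1$ nearly
independent uniform vectors. The trace of $g$ on these vertices is then a
nearly uniform non-empty subset. Letting $k\to\infty$, we see that
$|g|/m\to1/2$ in probability. By (i), the number of dependencies is
bounded in probability, and (iii) follows.
\end{proof}

\subsection{Exchangeable arrays and the cokernel}

Let $(\Gamma_{ij})_{i,j\ge1}$ be a random array over $\Z_2$ whose law is
invariant under separate permutations of rows and columns. The
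Aldous--Hoover theorem~\cite[Chapter~7]{Kal} represents it using
independent uniform variables $\omega,\xi_i,\zeta_j$. Given these, the
entries are independent, and the law of $\Gamma_{ij}$ is a fixed
measurable function of $(\omega,\xi_i,\zeta_j)$. Write
$b(\omega,\xi_i,\zeta_j)$ for the conditional mean of
$(-1)^{\Gamma_{ij}}$.

Wood's theorem~\cite[Theorem~1.3]{Wood} concerns $t\times(t+u)$ matrices
over $\Z_2$ with independent entries, each having either parity with
probability at least a fixed $\eps>0$. The entries need not be identically
distributed. It states that the law of the cokernel tends to $P_u$ as
$t\to\infty$. Applying it conditionally, we obtain:
\begin{equation}\label{eq:wood}
\text{if $b=0$ a.e., the cokernel of the $t\times(t+u)$ corner of $\Gamma$
tends in law to $P_u$.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:cok}]
List $V$ at random as $s_1,\ldots,s_m,x_1,x_2,\ldots$, conditioned on the
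first $m$ columns being a basis over $\F_2$. They are then a basis over
$\Z_2$, so $A_{x_i}=\sum_j\Gamma_{ij}A_{s_j}$ with $\Gamma_{ij}\in\Z_2$.

Fix $k>u$ and put $S'=\{s_{k+1},\ldots,s_m\}$. Apply
Lemma~\ref{lem:binary}(ii) to $S'$. When $S'$ is independent over $\F_2$,
the event on which we conditioned has probability
$\prod_{i\le k}(1-2^{-i})+o(1)$ given $S'$ and $x_1,\ldots,x_k$, apart
from an exceptional event of probability $o(1)$. This has two
consequences. First, the $k\times k$ corner of $\Gamma$ is asymptotically
uniform modulo $2$. Second, by Lemma~\ref{lem:binary}(i), the set
$S=S'\cup\{x_1,\ldots,x_{k-u}\}$ is within total variation distance
$2^{-k}/\eta_0+o(1)$ of a uniform $(m-u)$-element set. The group $G_S$ is
the cokernel of the $(k-u)\times k$ corner of $\Gamma$.

Since $\Z_2$ is compact, we may pass to a subsequence along which $\Gamma$
converges in law. The limit is separately exchangeable and uniform modulo
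$2$. Hence
\[
 0=\E\prod_{i,j\le2}(-1)^{\Gamma_{ij}}
 =\E\Bigl(\int b(\omega,\xi_1,\zeta)b(\omega,\xi_2,\zeta)\,d\zeta\Bigr)^2.
\]
For almost every $\omega$, the integral operator with kernel $b$ therefore
has zero product with its adjoint, so $b=0$ a.e. The event that a cokernel
is isomorphic to $G$ is both open and closed. Letting $n\to\infty$ and
then $k\to\infty$, the theorem follows from~\eqref{eq:wood}.
\end{proof}

\subsection{Further vectors in the span}

\begin{proof}[Proof of Theorem~\ref{thm:span}]
Let $S=(s_1,\ldots,s_{m-1})$ be a uniform list of distinct vertices. Put
$v(S)=\log_2|G_S|$, the least $2$-adic valuation of a maximal minor of
$A_S$. Let $\pi_v>0$ be the $P_0$-probability that a group has order
$2^v$. By Theorem~\ref{thm:cok}, $v(S)$ is bounded in probability and
\begin{equation}\label{eq:valuation}
 \Pr(v(S)=v)\to2^{1-v}\pi_v.
\end{equation}
Given $K_n\to\infty$, call $S$ \emph{rich} if its columns are independent
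over $\R$ and their span contains at least $K_n$ further columns. Suppose
that the probability of this does not tend to zero. Along a subsequence,
all the limits $\delta_v=\lim\Pr(S\text{ is rich},\,v(S)=v)$ exist, and
one is positive. Let $v_0$ be least with $\delta_{v_0}>0$.

Condition on $S$ being rich with $v(S)=v_0$. List the further vertices in
its span in random order as $x_1,x_2,\ldots$, and write
$A_{x_i}=\sum_j\Gamma_{ij}A_{s_j}$ with rational $\Gamma_{ij}$. Suppose
that the $t\times t$ corner has non-zero determinant of valuation $v$.
Interchanging $s_i$ with $x_i$ for $i\le t$ then gives a rich list $S^*$
with the same span and with $v(S^*)=v_0+v$. This interchange is injective.
It preserves probabilities before conditioning, since the probability of
$(S,x_1,\ldots,x_t)$ depends only on the span. Consequently
\begin{equation}\label{eq:exchange}
 \delta_{v_0}\Pr\bigl(\text{the $t\times t$ corner has determinant of
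 valuation }v\bigr)\le\delta_{v_0+v}+o(1).
\end{equation}
For the same reason, a property that holds for a uniform list with
probability $1-o(1)$ also holds for $S^*$, when $S^*$ is defined, except
with probability $o(1)$.

By~\eqref{eq:exchange} with $t=1$ and $v<0$, we have $\Gamma_{11}\in\Z_2$
with probability $1-o(1)$. If a row has an entry outside $\Z_2$, its
entries of least valuation form a dependency in $S$. By (R2), a positive
proportion of the row is then outside $\Z_2$. So each fixed row lies
entirely in $\Z_2$ with probability $1-o(1)$.

Pass to a limiting array over $\Z_2$, represented as above. For a finite
set $I$ of rows, the average of $\prod_{i\in I}(-1)^{\Gamma_{ij}}$ over
all $j$ is approximated in mean by the average over a large fixed number
of columns. It therefore converges, jointly with the array, to
$\chi_I=\int\prod_{i\in I}b(\omega,\xi_i,\zeta)\,d\zeta$. We claim that
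almost surely
\begin{enumerate}
\item[(a)] $\chi_{\{1,2\}}\le1-2\eta_0$;
\item[(b)] $\chi_{\{1,2,3,4\}}=0$ if the $4\times4$ corner has even column
sums and determinant $2$ modulo~$4$.
\end{enumerate}
For (a), the sum of the first two rows gives a dependency in
$S\cup\{x_1,x_2\}$. It has size at least $\eta_0m$, by (R2) and a union
bound over the $N^2$ pairs of vertices. For (b), the sum of the four rows
gives a dependency contained in $S^*$, and Lemma~\ref{lem:binary}(iii)
applies.

We deduce that $b=0$ a.e. Fix a typical $\omega$, and let
$\lambda_\xi(\zeta)$ be the conditional law of an entry modulo $4$. By
separability, for almost every $\xi$, each $L^1$-neighbourhood of
$\lambda_\xi$ contains $\lambda_{\xi'}$ for a set of $\xi'$ of positive
measure. Take $\xi_1,\ldots,\xi_4$ in such sets and let the neighbourhood
shrink. Then (a) gives
$\int b(\omega,\xi,\zeta)^2\,d\zeta\le1-2\eta_0$. So there are an even
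residue $e$, an odd residue $o$, and a set of $\zeta$ of positive measure
on which all four laws $\lambda_{\xi_i}(\zeta)$ give positive mass to both
$e$ and $o$. With positive conditional probability, the corner is
therefore congruent modulo $4$ to
\[
 \begin{pmatrix}o&o&e&e\\ o&e&o&e\\ e&o&o&o\\ e&e&e&o\end{pmatrix}.
\]
Each column sum is $2$ modulo $4$. Replacing the first row by half the sum
of the rows gives a matrix that is invertible modulo $2$, so the
determinant is $2$ modulo $4$. Now (b) gives
$\int b(\omega,\xi,\zeta)^4\,d\zeta=0$, as required.

Let $t\to\infty$ in~\eqref{eq:exchange}, using~\eqref{eq:wood} with $u=0$.
By~\eqref{eq:valuation},
\[
 \delta_{v_0}\pi_v\le\delta_{v_0+v}\le2^{1-v_0-v}\pi_{v_0+v}
 \qquad(v\ge0).
\]
Thus $\pi_{v_0+v}\ge2\pi_v$ for all large $v$. This is impossible, since
$0<\pi_v\le1$.
\end{proof}

\section{The small and intermediate degrees}\label{sec:low}

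\subsection{Small degrees}

Suppose $2\le d\le10^{-4}n$. For a uniform word $f$, put
$B=N^{-1}\sum_x(-1)^{f(x)}$. Lemmas~4 and~5 of~\cite{Log} give, for
large $n$, the bounds $m\le N^{0.0015}$ and
\begin{align}
 \E\bigl[(1+|B|)^r\ind_{\{m^{-3}\le|B|<1\}}\bigr]&\le N^{-2}
   &&(1\le r\le m),\label{eq:small1}\\
 \Pr(|B|\ge2^{-\ell})&\le2^{-(4/5)me^{-24\ell d/n}}
   &&(1\le\ell\le3\log_2m).\label{eq:small2}
\end{align}
A word vanishes on a uniform $(m-k)$-element set with probability at most
$((1+B)/2)^{m-k}$. By~\eqref{eq:small1}, the expected number of non-zero
words with $|B|\ge m^{-3}$ that do so is at most $2^kN^{-2}$. This
proves (R1).

For (R2), we bound the expected number of dependencies of size $w$. Since
$m^2=o(N)$, we may treat the points as independent at the cost of a factor
$2$. First let $8\le w\le n$. On a dependency, the rows of degree at most
one are orthogonal to themselves and to each other, so they have rank at
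most $w/2$. Half of the points thus lie in the affine span of the other
half. The expected number is at most $2(4m)^w(2^{w/2}/N)^{w/2}$, and these
bounds sum to $O(N^{-3})$.

Now let $n<w=\eta m$ with $\eta\le\eta_0$. The columns at $w$ independent
points sum to zero with probability $\E B^w$.
Applying~\eqref{eq:small2} with $\ell=\lceil\log_2(48/\eta)\rceil$ bounds
the expected number by
\[
 2(3/\eta)^w\bigl(2^{-\ell w}+2^{-m\eta^{0.01}/2}\bigr)\le4\cdot16^{-w},
\]
provided $\eta_0$ is small. Summing over $w>n$ proves (R2).

\subsection{Dependencies at intermediate degrees}

For the rest of this section, $d/n\to\gamma\in(0,1/2)$. The next lemma is
proved in Appendix~\ref{app:sums}.

\begin{lemma}[Sets with a prescribed sum]\label{lem:sums}
For $0<\eps<1/10$ there are constants $L,C$ with the following property.
If $d\ge C$, $k\le n$ and $w<m_{k,d-L}$, then at most
$(C2^{k+\eps(n-k)})^w$ sequences of $w$ distinct vertices have any given
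column sum over $\F_2$.
\end{lemma}

For $e\le d$, the ratio $m_{i,e}/m_{i-1,e}$ is always at most $2$. When
$i\ge(\frac12+\gamma)n$, it is at most $i/(i-e)\le1+2\gamma+o(1)$. So for
some $\eps=\eps(\gamma)\in(0,1/10)$,
\[
 m_{n,e}/m_{k-1,e}\le2^{(1-2\eps)(n-k+1)}\qquad(1\le k\le n,\ e\le d).
\]
Take $L$ from Lemma~\ref{lem:sums}, and note that $m=O(m_{n,d-L})$. Given
$w\le\eta_0m$, let $k$ be least with $m_{k,d-L}>w$. If $\eta_0$ is small,
then $k\le n$ and $m/w\le C2^{(1-2\eps)(n-k)}$. The expected number of
dependencies of size $w$ in a uniform $(m+1)$-element set is at most
\[
 \frac{(C2^{k+\eps(n-k)})^w}{w!}\Bigl(\frac{m+1}N\Bigr)^w
 \le\bigl(C2^{-\eps(n-k)}\bigr)^w\le(C\eta_0^{\eps})^w\le2^{-w}.
\]
Summing over $w\ge2^{d+1}$ proves (R2).

\subsection{Balance at intermediate degrees}

The low-weight bound of Sberlo and Shpilka~\cite{SS} implies that, for
$d<n/2$, the number of words of weight at most $2^{-\ell}N$ has binary
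logarithm at most $O(n^4)+17(2\ell+6)(d/n)^{\ell-1}m$. A word of weight at
least $2^{-\ell-1}N$ vanishes on a uniform $(m-k)$-element set with
probability at most $\exp(-2^{-\ell-2}m)$, and $m2^{-d}$ grows
exponentially. Summing over $\ell\le d$ shows that, for some constant
$\eta_1>0$, non-zero words of weight at most $\eta_1N$ may be ignored
in (R1).

Suppose that (R1) fails. Along a subsequence there is then a weight
$w\ge\eta_1N$, with $w/N$ bounded away from $1/2$, with the following
property. With probability at least $N^{-2}$, some word of weight $w$
vanishes at independent uniform points $U=(u_1,\ldots,u_{m-k})$. Condition
on this event, and let $F$ be such a word. We fix a small $\delta>0$, then
a large odd $J$, and then a large $L$.

\smallskip\noindent\emph{Conditioning until the marginals are stable.}
Put $j=d-\lceil\gamma L/2\rceil$. For a subspace $E_0$ of codimension $L$,
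let $\Omega(E_0)$ list the restrictions of $F$ to all cosets of $E_0$,
each taken modulo polynomials of degree at most $j$. In suitable
coordinates, it is determined by the coefficients of those monomials that
use fewer than $\gamma L/2$ of the first $L$ variables. For large $n$
there are at most $\zeta^2m$ of these, where $\zeta=\zeta(L)\to0$ as
$L\to\infty$.

Choose independent uniform subspaces $E_1,E_2,\ldots$ of codimension $L$,
and let $M_i=(E_l,\Omega(E_l))_{l\le i}$. The probabilities
$\Pr(F(x)=1\mid M_i)$ form a martingale in $[0,1]$. Hence there is
$0\le i<1/\zeta$ such that, for uniform $x\in V$,
\begin{equation}\label{eq:stable}
 \E(\pi'_x-\pi_x)^2\le\zeta,\qquad
 \pi_x=\Pr(F(x)=1\mid M_i),\quad\pi'_x=\Pr(F(x)=1\mid M_{i+1}).
\end{equation}
Put $M=M_i$, $B=\{x:|\pi_x-\frac12|\ge\delta\}$ and $\theta=1-|B|/N$.

\smallskip\noindent\emph{A lower bound on the entropy.}
Take relative entropies with respect to the uniform law. Then
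$\KL(U\mid M)\le\zeta m+O(n)$, and superadditivity gives
\[
 H(F\mid M)+\KL(U\mid M)\ge\KL(U\mid F,M)\ge\sum_l\KL(u_l\mid F,M)
 \ge\sum_l\E\ln\frac1{1-\pi_{u_l}}.
\]
The last step holds because, given $u_l$, the word $F$ is confined to the
event $F(u_l)=0$. Put $\phi(\pi)=\min\{\ln2,-\ln(1-\pi)\}$. Pinsker's
inequality and $\sum_l\KL(u_l\mid M)\le\KL(U\mid M)$ now give
\begin{equation}\label{eq:mid-lower}
 H(F\mid M)/m\ge\E\phi(\pi_x)-\delta.
\end{equation}

\smallskip\noindent\emph{An upper bound on the entropy.}
Let $E$ be a uniform coset of $E_{i+1}$, and put
$r=m_{n-L,d}\sim(1-\gamma)^Lm$. The law of $E$ can be obtained by choosing
random affine coordinates and setting a random $L$ of them to zero. Each
monomial survives this with probability at least $(1-\gamma)^L-o(1)$.
Shearer's inequality, applied to the coefficients, gives
\begin{equation}\label{eq:shearer}
 H(F\mid M)/m\le H(F|_E\mid M,E)/r+o(1).
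\end{equation}

Let $F_1,\ldots,F_J$ be copies of $F$ that are conditionally independent
given $M_{i+1}$. Each $g_l=(F+F_l)|_E$ has degree at most $j$. Their joint
entropy given $E$ is at most $Jm_{n-L,j}$, which is at most $\delta r$ for
large $L$. For $x\in B\cap E$, predict $F(x)$ by
$\Maj_lg_l(x)+\ind_{\{\pi_x>1/2\}}$. This is wrong exactly when
$\Maj_lF_l(x)\ne\ind_{\{\pi_x>1/2\}}$. By~\eqref{eq:stable} and
Hoeffding's inequality, a uniform point of $E$ lies in $B$ and is wrongly
predicted with probability at most
$\nu=4\zeta/\delta^2+e^{-J\delta^2/2}$.

Choose uniform affine coordinates $(z,y)\in\F_2^{n-L-1}\times\F_2$ on $E$.
Form $X$ by taking both points above each $z$ with $|z|<d$, and one point
above each $z$ with $|z|=d$, choosing a point of $B$ when possible. Then
$|X|=r$. A word on $E$ that vanishes on $X$ has zero derivative in $y$,
and is therefore zero. So $F|_X$ determines $F|_E$.

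The pair above a given $z$ is a uniform pair in $V$, independent of $M$.
Also $\binom{n-L-1}d\sim(1-2\gamma)r$. It follows that
\[
 \E|X\setminus B|=r\,\E[\theta-(1-2\gamma)\theta(1-\theta)]+o(r).
\]
The expected number of wrong predictions in $X\cap B$ is at most $2\nu r$,
so their positions have entropy at most $rh(2\nu)\le\delta r$.
With~\eqref{eq:shearer}, this gives
\begin{equation}\label{eq:mid-upper}
 H(F\mid M)/m\le\ln2\;\E[\theta-(1-2\gamma)\theta(1-\theta)]+3\delta.
\end{equation}

We have $\phi(\pi_x)\ge\ln2-2\delta$ off $B$, and $\phi(\pi_x)\ge\pi_x/2$
on $B$. Comparing~\eqref{eq:mid-lower} with~\eqref{eq:mid-upper}, we find
a value of $M$ for which
$\theta(1-\theta)+N^{-1}\sum_{x\in B}\pi_x=O(\delta)$. Then
$w/N=N^{-1}\sum_x\pi_x=\theta/2+O(\delta)$ is within $O(\delta)$ of $0$ or
of $1/2$. For small $\delta$ this is a contradiction, and (R1) follows.

\section{The near-central degrees}\label{sec:central}

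In this section $d/n\to1/2$, and $d$ may lie on either side of $n/2$. Put
\[
 \alpha=m/N,\qquad\mu=\min\{\alpha,1-\alpha\},\qquad
 \Delta=2^{-n}\binom nd,\qquad\beta=\Delta/\mu.
\]
Standard binomial estimates give, whenever $|d-n/2|\le n/10$,
\begin{equation}\label{eq:beta}
 \beta\asymp n^{-1/2}+|1-2d/n|,\qquad\ln(e/\mu)=O(\beta^2n).
\end{equation}
So here $\beta\to0$, and both $\mu$ and $\Delta$ are $N^{-o(1)}$. Write
$U_p$ for a set containing each point independently with probability $p$.

\begin{lemma}[Balance near the centre]\label{lem:balance}
Fix $0<\eps<1/4$ and put $p=\alpha-N^{-1/3}$. For large $n$, with
probability at least $1-N^{-4}$, every non-zero word vanishing on $U_p$
has weight between $(\frac12-\eps)(N-m)$ and $(\frac12+\eps)(N-m)$.
\end{lemma}

A uniform $(m-k)$-element set can be coupled to contain $U_p$, except with
probability $\exp(-N^{1/3})$. Thus the lemma gives (R1). Applied in degree
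$n-d-1$ to the complement of the sample, it gives (R2). It therefore
completes the proof of Theorem~\ref{thm:regular}.

\subsection{Three estimates for linear codes}

For a binary linear code $\M$ and a set $U$ of coordinates, let $a_\M(U)$
be the dimension of the subcode vanishing on $U$. The \emph{nullity} of
$U$ is $|U|-\dim\M+a_\M(U)$. The first estimate is proved in
Appendix~\ref{app:rank}.

\begin{lemma}[Expected rank]\label{lem:window}
There is an absolute constant $c>0$ such that the following holds. Let
$d/n\to1/2$. Let $E$ be empty, or a subspace of codimension $L$, where
$L\to\infty$ and $L=o(n)$. Let $\M$ be a linear code on $V\setminus E$
that consists of restrictions of words and contains the restriction of
every word vanishing on $E$. Let $\rho=\dim\M/|V\setminus E|$. For large
$n$, uniformly in $\M$,
\[
 \E a_\M(U_p)\le N^{1-c}\qquad\text{if }p\ge\rho+\Delta e^{-c\sqrt n}.
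\]
If $p\le\rho-\Delta e^{-c\sqrt n}$, the expected nullity of $U_p$ is at
most $N^{1-c}$.
\end{lemma}

The second is a form of an inequality of Samorodnitsky~\cite{Sam}.

\begin{lemma}\label{lem:sampling}
Let $X$ contain each coordinate $x$ independently with probability
$\xi_x\le\xi\le1/2$. If $g$ is a random element of a fixed coset of $\M$,
then
\[
 H(g)\le(2\ln2+O(\xi))\sum_x\xi_x\Pr(g(x)=1)+\ln2\;\E a_\M(X).
\]
\end{lemma}

\begin{proof}
Put $\theta_x=2^{1-\xi_x}-1$. For any numbers $\theta_x\in[0,1]$, the
function $f\mapsto\prod_x\theta_x^{f(x)}$ has non-negative Fourier
transform. Its sum over a coset of a subspace is thus at most its sum over
the subspace. Gibbs' inequality now gives
\[
 H(g)\le\sum_x\ln(1/\theta_x)\Pr(g(x)=1)
       +\ln\sum_{f\in\M}\prod_x\theta_x^{f(x)}.
\]
As a function of one $\theta_x$, the last term is $\ln(P+Q\theta_x)$, where
$0\le Q\le P$ by the same observation. For $0\le s\le1$, concavity gives
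$1+\theta_xs\le(1+s)^{1-\xi_x}$. So this term does not decrease on average
when $\theta_x$ is replaced by $0$ with probability $\xi_x$ and by $1$
otherwise. Doing this at every coordinate turns it into
$\ln2\;\E a_\M(X)$.
\end{proof}

\begin{lemma}\label{lem:transfer}
If $\theta>0$ and $p'\ge p+\theta p(1-p)$, then every random set $U'$
satisfies
\[
 \E a_\M(U')\le\E a_\M(U_p)+\KL(U'\,\|\,U_{p'})/\theta.
\]
\end{lemma}

\begin{proof}
Put $q=1-p$. By Jensen's inequality,
$e^{q\theta}-1\ge qe^{-p\theta}(e^\theta-1)\ge(1-p')(e^\theta-1)$.
Convexity then gives $\ln(p'+(1-p')e^s)\le qs$ for $0\le s\le\theta$.
Adding a coordinate lowers $\theta a_\M$ by an amount in $[0,\theta]$, and
this remains true after averaging over other coordinates. Averaging one
coordinate at a time yields
$\ln\E e^{\theta a_\M(U_{p'})}\le\theta\,\E a_\M(U_p)$. Now apply Gibbs'
inequality.
\end{proof}

\subsection{Entropy bounds for an unbalanced word}

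Suppose that Lemma~\ref{lem:balance} fails. Along a subsequence there is
then a weight $w>0$ outside the stated interval such that, with
probability at least $N^{-5}$, some word of weight $w$ vanishes on $U_p$.

We first show that $w=N^{1-o(1)}$, by the argument of~\cite{KLP}. Suppose
$w\le N^{1-c}$ and put $\ell=\lfloor\log_2(N/4w)\rfloor$. For a word $f$
of weight $w$ and a uniform $\ell$-dimensional subspace $H$, the sum
$\sum_{v\in H}f(x+v)$ equals $f(x)$ with probability at least $3/4$. This
sum is a polynomial of degree at most $d-\ell$ on $V/H$, and $f$ is the
majority of $O(n)$ such sums. There are therefore at most
$\exp(O(n^3+nm_{n-\ell,d-\ell}))$ words of weight $w$. Here
$m_{n-\ell,d-\ell}\le8we^{-c'n}$ for a constant $c'>0$. Each word vanishes
on $U_p$ with probability at most $e^{-pw}$, where $p=N^{-o(1)}$ and
$w\ge2^{n-d}$. The union bound contradicts the choice of $w$.

Let $U$ be $U_p$ conditioned on the event above, and let $F$ be a uniform
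word of weight $w$ vanishing on $U$. The law of $(U,F)$ is affine
invariant, and $\KL(U\,\|\,U_p)=O(n)$. By the bounded-differences
inequality, a $1$-Lipschitz function of $U$ differs from its unconditioned
mean by $O(\sqrt{nN})$ on average. In particular $w=O((1-p)N)$. Put
\[
 \eta=\min\Bigl\{\frac w{(1-p)N},\frac34\Bigr\},\qquad
 \kappa=\ln\frac1{1-\eta},\qquad t=1-\frac\kappa{\ln2}.
\]
Then $1-2\eta=2^t-1$, and $t$ is bounded away from $0$. We shall show that
two predictors of $F$ each have correlation at most about $t$ with $F$,
and that these bounds are incompatible with a bias of $2^t-1$.

Put $L=\lceil\ln^2(1/\beta)\rceil$, $L_0=\lceil\sqrt L\,\rceil$ and
$j=d-\lfloor L/2-L^{4/5}\rfloor$. Fix subspaces $E\subset E^*$ of
codimensions $L$ and $L_0$. By Pascal's identity and $\beta L^2\to0$, the
code $\RM(n-L',d-i)$ has rate
\begin{equation}\label{eq:rates}
 \alpha+(L'/2-i+o(1))\Delta\qquad(0\le i\le L'\le L).
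\end{equation}
Writing $R_e=m_{n-L,e}-p|E|$, we obtain the three scales
\[
 R:=R_d\sim\tfrac12L\Delta|E|,\qquad R_j\sim L^{4/5}\Delta|E|,\qquad
 R^*:=\Delta|E^*|.
\]
Call a quantity \emph{negligible} if it is $O(N^{1-c})$ for a constant
$c>0$. Both $\eta R/L$ and $\eta R^*/L$ are $N^{1-o(1)}$, so they dominate
negligible quantities. For a random function $\varphi$ on $E\setminus U$,
put
\[
 \langle\varphi\rangle=\frac1{(1-p)|E|}\,\E\sum_{x\in E\setminus U}\varphi(x).
\]
Then $\langle1\rangle=1+o(\eta)$ and $\langle F\rangle=w/((1-p)N)$.

\begin{lemma}\label{lem:upper}
Let $e\in\{j,d\}$, and let $Y$ be a random variable that determines
$U\cap E$. Suppose $g:E\to\F_2$ vanishes on $U\cap E$ and lies in a coset
of $\RM(n-L,e)$ determined by $Y$. Then
\[
 H(g\mid Y)\le(2\ln2+o(1))R_e\langle g\rangle+o(\eta R).
\]
\end{lemma}

\begin{proof}
Given $Y$, apply Lemma~\ref{lem:sampling} to the subcode vanishing on
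$U\cap E$, with $\xi_x=(1+L^{-1/2})R_e/((1-p)|E|)=O(L\beta)$ on
$E\setminus U$. Before $U$ is conditioned, $(U\cap E)\cup X$ is a product
sample whose density exceeds the rate by $L^{-1/2}R_e/|E|$. By
Lemma~\ref{lem:window}, the last term in Lemma~\ref{lem:sampling} has
negligible mean.
\end{proof}

\begin{lemma}\label{lem:lower}
Let $(E',R')$ be $(E,R)$ or $(E^*,R^*)$, and put $N'=N-|E'|$. Let $Y$ be a
function of $(U,F)$, and let $k=k(Y)\in[0,2R']$. Form $U'$ by deleting each
point of $U\setminus E'$ independently with probability $k/(pN')$. Then
\[
 H(F\mid Y,U')\ge\kappa\,\E k-I-o(\eta R'),
\]
where $I=\KL(U\setminus E'\mid Y)$ is taken relative to the product law of
density $p$.
\end{lemma}

\begin{proof}
Let $W$ be the deleted set. Under the product law, $U'$ has density
$p'=p-k/N'$. Given $U'$, the set $W$ then contains each of the other
$M=N'-|U'|$ points independently with probability $q=k/((1-p')N')$.
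Relative to this law, the chain rule gives
\[
 \KL(W\mid F,Y,U')\le H(F\mid Y,U')+I.
\]
In fact $W$ avoids the $w'$ points outside $E'$ at which $F=1$. Gibbs'
inequality, applied to $\kappa|W|$ on this event, gives
\begin{align*}
 \KL(W\mid F,Y,U')
 &\ge\kappa\,\E|W|-\E\ln\bigl[(1-q)^{w'}(1-q+qe^\kappa)^{M-w'}\bigr]\\
 &\ge\kappa\,\E|W|-e^\kappa\,\E[q(\eta M-w')].
\end{align*}
Here $\E|W|=\E k+o(R')$ and $q=O(R'/((1-p)N))$. Also $M\le N-|U|+|W|$ and
$R'=o((1-p)N)$, while $\E(w-w')=w|E'|/N=o(w)$. Hence
$\E(\eta M-w')_+=o(\eta(1-p)N)$. Since $\kappa=O(\eta)$, the lemma follows.
\end{proof}

\subsection{Two bounds on prediction}

For a coset $E'$ of $E$, let $\sigma_{E'}$ be the class of $F|_{E'}$ modulo
polynomials of degree at most $j$. For $x\in E'\setminus U$, put
\[
 b_x=\E\bigl[(-1)^{F(x)}\bigm|\sigma_{E'},\,U\cap E'\bigr].
\]

\begin{lemma}\label{lem:first}
$\langle(|b|-t)_+\rangle=o(\eta)$.
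\end{lemma}

\begin{proof}
Let $\Omega$ list the classes $\sigma_{E'}$ for $E'\subset E^*$, and put
$Y=(U\cap E^*,\Omega)$. Index these cosets by $y\in\F_2^{L-L_0}$. A
coefficient of $F|_{E'}$ of degree greater than $j$ is a polynomial in $y$
of degree less than $d-j$. So $\Omega$ is determined by $F$ on the cosets
with $|y|<d-j$. By Hoeffding's inequality, these form a proportion at most
$\exp(-L^{3/5})$ of the cosets. Each has
$H(F|_{E'}\mid U\cap E')=O(\eta R)$, by Lemma~\ref{lem:upper}. Therefore
\begin{equation}\label{eq:info}
 I:=\KL(U\setminus E^*\mid Y)\le O(n)+H(\Omega\mid U\cap E^*)
 =O\bigl(Le^{-L^{3/5}}\eta R^*\bigr).
\end{equation}

Put $B=\{x\in E^*\setminus U:|b_x|>t\}$, $\xi=\Delta/(1-p)$ and
$k=\min\{\xi|B|,2R^*\}$. The truncation changes $\E k$ negligibly. With
$U'$, $N'$ and $p'=p-k/N'$ as in Lemma~\ref{lem:lower},
\begin{equation}\label{eq:first-lower}
 H(F\mid Y,U')\ge\kappa\xi\,\E|B|-o(\eta R^*).
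\end{equation}

Given $Y$, choose $X\subseteq E^*\setminus U$ with probabilities
$\xi_x=\xi(\ind_B(x)+1/L)$. We claim that the space of words vanishing on
$(U\cap E^*)\cup X\cup U'$ has expected dimension $o(\eta R^*)$.

The set $(U\cap E^*)\cup X$ lies in a set which, before $U$ is
conditioned, is a product sample of density $p+2\Delta$ in $E^*$.
By~\eqref{eq:rates} and Lemma~\ref{lem:window}, its expected nullity is
negligible. The words vanishing on it therefore form a space of dimension
\[
 pN'-\xi|B|-R^*/L\le p'N'-R^*/L,
\]
up to an error of negligible mean absolute value. Let $\M$ be the
restriction of this space to $V\setminus E^*$. The kernel of the
restriction consists of words of $\RM(n-L_0,d-L_0)$ on $E^*$ that vanish
on $U\cap E^*$. Its expected dimension is negligible, again
by~\eqref{eq:rates} and Lemma~\ref{lem:window}.

The event $\dim\M>p'N'-R^*/(2L)$ has probability $O(N^{-c})$, so it
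contributes negligibly. Off this event, apply Lemma~\ref{lem:window} to
$\M$ at density $p'-R^*/(4LN')$. Then apply Lemma~\ref{lem:transfer},
conditionally on $(Y,X)$, with
\[
 \theta=\frac{R^*}{8L\mu N}=\frac{\beta2^{-L_0}}{8L}=e^{-O(\sqrt L)}.
\]
The relative entropy of $U'$ given $(Y,X)$ is at most $I$. So
$\E a_\M(U')$ is at most $I/\theta$ plus a negligible term.
By~\eqref{eq:info}, this is $o(\eta R^*)$, which proves the claim.

Let $\hat F$ be the indicator of $\{x\in E^*\setminus U:b_x<0\}$. Given
$(Y,U')$, apply Lemma~\ref{lem:sampling} to $F+\hat F$, using the code of
words vanishing on $(U\cap E^*)\cup U'$. The conditional probability that
$F(x)\ne\hat F(x)$, given the data defining $b_x$, is $(1-|b_x|)/2$. This
is at most the conditional probability that $F(x)=1$. Hence
\[
 H(F\mid Y,U')\le\xi\ln2\;\E\sum_{x\in B}(1-|b_x|)+o(\eta R^*).
\]
Since $\kappa=(1-t)\ln2$, comparison with~\eqref{eq:first-lower} gives
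$\xi\,\E\sum_{x\in B}(|b_x|-t)=o(\eta R^*)$. By translation invariance,
all cosets of $E$ in $E^*$ contribute equally. Dividing by $R^*$ proves
the lemma.
\end{proof}

\begin{lemma}\label{lem:second}
$\langle\frac32b-\frac12b^3\rangle\le t+o(\eta)$.
\end{lemma}

\begin{proof}
Put $f=F|_E$. Apply Lemma~\ref{lem:lower} with $E'=E$, $Y=U\cap E$ and
$k=(1-1/L)R$, so that $I=O(n)$. The words vanishing on $E$ form a space of
dimension $pN'-R+N^{2/3}$. By Lemma~\ref{lem:window}, the subspace that
also vanishes on $U'$ has negligible expected dimension. Thus
$H(F\mid f,U')$ is negligible, and
\begin{equation}\label{eq:second-lower}
 H(f\mid U\cap E)\ge\kappa R-o(\eta R).
\end{equation}

Let $f_1,f_2,f_3$ be copies of $f$ that are conditionally independent
given $(\sigma_E,U\cap E)$. Each $g_i=f+f_i$ has degree at most $j$ and
satisfies $\langle g_i\rangle=O(\eta)$. Since $R_j=o(R)$,
Lemma~\ref{lem:upper} gives $H(g_i\mid U\cap E)=o(\eta R)$. Moreover,
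\[
 g:=\Maj(f_1,f_2,f_3)=f+\Maj(g_1,g_2,g_3).
\]
Applying Lemma~\ref{lem:upper} to $g$, with $e=d$ and
$Y=(U\cap E,g_1,g_2,g_3)$, we obtain
\[
 H(f\mid U\cap E)\le2\ln2\;R\langle g\rangle+o(\eta R).
\]
The conditional mean of $(-1)^{g(x)}$ is $\frac32b_x-\frac12b_x^3$.
Comparison with~\eqref{eq:second-lower} completes the proof.
\end{proof}

\subsection{Completion of the proof of Lemma~\ref{lem:balance}}

Since $t$ is bounded away from zero, Lemma~\ref{lem:first} excludes $t<0$.
So $t$ is bounded below by a positive constant, $1-t\ge\eta$, and
$\langle b\rangle=2^t-1+o(\eta)$. The identity
\[
 b^3=\tfrac14t^3+\tfrac34t^2b+(b-t)(b+t/2)^2
\]
and Lemma~\ref{lem:first} give
\[
 \langle\tfrac32b-\tfrac12b^3\rangle
 \ge(2^t-1)\bigl(\tfrac32-\tfrac38t^2\bigr)-\tfrac18t^3-o(\eta).
\]
Write $(2^t-1)/t=\ln2+\sum_{i\ge1}c_it^i$. The $c_i$ are positive, their
sum is $1-\ln2$, and $\sum_iic_i=2\ln2-1<2(1-\ln2)$. For $0<t\le1$,
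Jensen's inequality therefore gives
$(2^t-1)/t\ge\ln2+(1-\ln2)t^2\ge(2+t^2)/3$. Substituting,
\[
 \langle\tfrac32b-\tfrac12b^3\rangle\ge t+\tfrac18t^3(1-t^2)-o(\eta)
 \ge t+c\eta.
\]
This contradicts Lemma~\ref{lem:second}. Lemma~\ref{lem:balance} and
Theorem~\ref{thm:regular} are proved.\qed

\section{Deduction of the all-degree theorem}\label{sec:deduction}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
By~\cite{Xie}, \cite{Central} and Theorem~\ref{thm:regular}, it suffices
to work along a regular sequence. A \emph{circuit} is a minimal set of
vertices whose columns are dependent over $\R$. Given a linear order on
$V$, a \emph{broken circuit} is a circuit with its least element removed.
By the theorems of Whitney and
Zaslavsky~\cite[Theorems~2.5 and~4.12]{Stanley}, $T_{n,d}$ equals the
number of subsets of $V$ containing no broken circuit, whatever the order.

The least vertex $v$ belongs to no broken circuit. So
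\[
 T_{n,d}=2\sum_{i=0}^{m-1}q_i\binom{N-1}i,
\]
where $q_i$ is the proportion of $i$-element subsets of $V\setminus\{v\}$
that contain no broken circuit. This property passes to subsets, so
$q_i\ge q_{m-1}$ and $T_{n,d}\ge q_{m-1}Q_{n,d}$.

Choose the order uniformly, and independently choose a uniform
$(m-1)$-element set $S\subseteq V$. Fix $\eps>0$. By
Theorems~\ref{thm:cok} and~\ref{thm:span}, with probability at least
$1-\eps-o(1)$ the columns of $S$ are independent over $\R$ and their span
contains at most $K$ further columns $A_x$. Each such $x$ lies in a unique
circuit inside $S\cup\{x\}$. This circuit contains a binary dependency. By
(R2) and a union bound over $x$, we may assume that all these circuits
have at least $\eta_0m$ elements.

The set $S$ then contains a broken circuit only if one of these vertices
$x$ is the least element of its circuit. That has probability at most
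$K/(\eta_0m)=o(1)$. Finally, $\Pr(v\notin S)\ge1/2$, so
$\E q_{m-1}\ge1-2\eps-o(1)$. Since $\eps$ was arbitrary, the theorem
follows.
\end{proof}

\section{Conclusions and open questions}

The evaluation vectors on the cube satisfy many linear relations.
Theorem~\ref{thm:count} shows that, at every degree, these relations
remove only a vanishing proportion of the chambers allowed by general
position.

Our proof uses compactness and gives no rate of convergence. What is the
order of $1-T_{n,d}/Q_{n,d}$ for $2\le d<n/2$? We also expect that
Theorem~\ref{thm:span} holds with $K=0$, and that Theorem~\ref{thm:cok}
has an analogue at every odd prime. We have not proved either statement.
The second would need a substitute for the affine symmetry of the binary
code.

\appendix
\section{The estimate for expected rank}\label{app:rank}

\subsection{Thresholds and a comparison inequality}\label{app:thresholds}

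Let $\M$ be a binary linear code on a set $X$. Give the coordinates
independent uniform labels $\ell_x\in[0,1]$, so that
$U_p=\{x:\ell_x\le p\}$. The \emph{threshold} $\tau_x$ is the least $p$
for which coordinate $x$ is a linear combination of the coordinates in
$U_p\setminus\{x\}$, or $1$ if there is no such $p$. It does not depend on
$\ell_x$, and $\{x:\ell_x<\tau_x\}$ is the greedy basis. Hence
\begin{equation}\label{eq:area}
 \E a_\M(U_p)=\sum_x\E(\tau_x-p)_+,\qquad\sum_x\E\tau_x=\dim\M.
\end{equation}
These are the usual area identities~\cite{KKM}. The expected nullity is
$\sum_x\E(p-\tau_x)_+$, and the threshold of $x$ in the dual code has the
law of $1-\tau_x$.

For a code $\M$ on $X\times\F_2$, write its elements as $(f_0,f_1)$, and
define two codes on $X$ by
\[
 \M_+=\{f:(f,f)\in\M\},\qquad\M_-=\{f_0+f_1:(f_0,f_1)\in\M\}.
\]
Their dimensions sum to $\dim\M$. Let $\tau_x^\pm$ be their thresholds,
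both computed from the same labels on $X$.

\begin{lemma}\label{lem:pair}
For $0<p<1$,
\[
 \E a_\M(U_p)\le\sum_{x\in X}\E\min_{0\le\delta\le p(1-p)}
 \bigl\{(\tau_x^+-p-\delta)_++(\tau_x^--p+\delta)_+\bigr\}.
\]
\end{lemma}

\begin{proof}
Generate $U_p$ as follows. Above $x$, take both points if $\ell_x\le p^2$
and neither if $\ell_x\ge2p-p^2$. Otherwise take one of the two at random,
and call $x$ \emph{single}. For a single $x$, write
$\ell_x=p\pm\delta_x$ with $\delta_x\ge0$. The sign is uniform.

Visit the single points in decreasing order of $\delta_x$. If
$\tau_x^->p-\delta_x$ and $\tau_x^+\le p+\delta_x$, replace the point
above $x$ by both points when $\ell_x<p$, and by neither when $\ell_x>p$.
Given all the $\delta_y$ and the labels of the non-single points, these
two conditions depend only on the signs already visited. Since $a_\M$ is
supermodular, no step decreases its expectation.

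In the final set, let $I_+$ and $I_-$ consist of the $x$ with at least one
point and with two points above them. If $(f_0,f_1)$ vanishes on the final
set, then $f_0+f_1$ vanishes on $I_-$. If also $f_0=f_1$, then $f_0$
vanishes on $I_+$. So the final value of $a_\M$ is at most
\[
 a_{\M_+}(I_+)+a_{\M_-}(I_-)\le|B_+\setminus I_+|+|B_-\setminus I_-|,
\]
where $B_\pm$ are the greedy bases. No point of $B_+$ was emptied by a
replacement. Let $\delta$ be the point of $[0,p(1-p)]$ nearest to
$\tau_x^+-p$. Averaging over $\ell_x$, the contribution of $x$ is
$(\tau_x^+-p-\delta)_++(\tau_x^--p+\delta)_+$. This value of $\delta$
attains the minimum.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:window}}

\noindent\emph{The class of codes.}
Take $E=\{x_1=\cdots=x_L=0\}$ or $E=\varnothing$, put $X=V\setminus E$, and
let $\mathcal K(n,d)$ be the class of codes in the lemma. An affine map
fixing $E$ pointwise changes each word by a word vanishing on $E$, so it
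preserves $\M$. These maps act transitively on $X$. Thus all the
thresholds have the same law. We write $\tau$ for one of them, and note
that $\E\tau=\rho$.

The dual of $\M$ lies in $\mathcal K(n,n-d-1)$. Splitting along $x_n$
gives $\M_+\in\mathcal K(n-1,d)$ and $\M_-\in\mathcal K(n-1,d-1)$. Say
that the codes in $\mathcal K(n-k,d-i)$ with $0\le i\le k$, and their
duals, have \emph{level} $k$. We use levels up to $\beta_1n$, where
$\beta_1$ is a small absolute constant. For a code in $\mathcal K(n',d')$,
the symbols $\alpha,\Delta,\beta$ refer to $(n',d')$, and
$D=\binom{n'}{d'}$. A subscript $z$ replaces $d'$ by
$d'+\lfloor z\rfloor$. By~\eqref{eq:beta}, every value of $\beta_z$ used
below is $O(\beta_1)$.

\smallskip\noindent\emph{Initial estimates.}
For a Reed--Muller code in this range, \cite[Lemma~10]{Log} and duality
give $\E|\tau-\alpha|\le C\mu\ln(1/\mu)/n\le C\beta\Delta$. The
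sharp-threshold inequality~\cite[equation~(10.8)]{OD}, as applied
in~\cite[Appendix~B]{Log}, states that the log-odds of $\{\tau\le p\}$ has
derivative at least $cn/(s\ln(e/s))$, where $s=p(1-p)$.
By~\eqref{eq:beta}, the log-odds therefore increases by at least
$c/\beta_1\ge10$ between $\alpha_i$ and $\alpha_{i+1}$.

For a general code in the class, and any set $U$ in the cube,
\[
 a_\M(U\cap X)\le a_{\RM}(U)+|U\cap E|-m_{n'-L,d'-L},
\]
since words supported in $E$ restrict to zero. At density $\alpha$, the
last two terms together have mean at most
$m_{n'-L,d'}-m_{n'-L,d'-L}\le L(0.6)^LD$. Using duality as well, we obtain
$\E|\tau-\alpha|\le10^{-4}\Delta$.

Let $p(z)$ be piecewise linear, with $p(0)=\rho$ and $p(i)=\alpha_i$ for
integers $i\ne0$. Put $Z=p^{-1}(\tau)$ and $a(z)=\E a_\M(U_{p(z)})$. Then
\begin{equation}\label{eq:initial}
 \Pr(|Z|>1/16)\le1/100,\qquad
 \Pr(Z>z)\le Ce^{-10z}\quad(0\le z\le2\beta_1n).
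\end{equation}
For the second bound, each $x\in X$ lies in an affine hyperplane contained
in $X$. So $\tau$ is at most the threshold of $\RM(n'-1,d')$ on that
hyperplane.

\smallskip\noindent\emph{The gain from one split.}
Use subscripts $\pm$ for quantities attached to $\M_\pm$. By Pascal's
identity, $p(z)=(p_+(z)+p_-(z))/2$ and $D=D_++D_-$. The slopes of $p_\pm$
are of order $\Delta_z$, and so is $\delta_0=(p_+(z)-p_-(z))/2$. Also
$2\delta_0\le p(z)(1-p(z))$.

Taking $\delta=\delta_0$ in Lemma~\ref{lem:pair} gives
$a(z)\le a_+(z)+a_-(z)$. If $z$ lies between $Z_+$ and $Z_-$, moving
$\delta$ lowers the summand by at least
$c\Delta_z\min\{|Z_+-z|,|Z_--z|,1\}$. For an interval $J=[u,u+\frac14]$,
put $G=\min\{(Z-u)_+,\frac14\}$. Integration gives
\begin{equation}\label{eq:gain}
 \int_J(a_++a_--a)\,dz\ge cD_u\,\E(G_+-G_-)^2.
\end{equation}

Put $t_1=p_-(u+\frac14)$ and $t_2=p_+(u)$, so that $t_2-t_1\ge c\Delta_u$.
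The variable $G_-$ depends only on the process $(U_t)_{t\le t_1}$, and
$G_+$ only on $(U_t)_{t\ge t_2}$. Let $f=\E[G_+\mid U_{t_2}]$. Conditioning
$f$ on $U_{t_1}$ multiplies its Fourier coefficients of degree $i$ by
$\varrho^i$, where
\[
 1-\varrho^2=\frac{t_2-t_1}{t_2(1-t_1)}\ge c\beta_u\ge cn^{-1/2}.
\]
By the Markov property, $G_+$ and $G_-$ have correlation at most
$\varrho$. Hence
\begin{equation}\label{eq:poincare}
 \E(G_+-G_-)^2\ge cn^{-1/2}(\Var G_++\Var G_-).
\end{equation}
Similarly $\E G_+G_-\le\|T_\varrho f\|_2\|G_-\|_2$, where $T_\varrho$ is
the noise operator.

Suppose that $\Pr(Z_+>u)\le e^{-\Lambda}$, where $1\le\Lambda\le n$. Then
$f$ is supported on an event of at most this probability. We bound
$\|T_\varrho f\|_2/\|f\|_2$ in two ways. Since
$(\E f)^2\le e^{-1}\E f^2$, it is at most $1-c\beta_u$. Next, the
hypercontractive inequality~\cite[Chapter~10]{OD} states that
$\|T_\varrho f\|_2\le\|f\|_{q/(q-1)}$ if $q>2$ and
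$\varrho\le(q-1)^{-1/2}\lambda^{1/2-1/q}$, where
$\lambda=\min\{t_2,1-t_2\}$. Take $q=2+c\beta_u/\ln(e/\lambda)$. By
H\"older's inequality and~\eqref{eq:beta}, the ratio is at most
$\exp(-c\Lambda/(\beta_un))$. One of $\beta_u$ and $\Lambda/(\beta_un)$ is
at least $\sqrt{\Lambda/n}$, so
\begin{equation}\label{eq:hyper}
 \E(G_+-G_-)^2\ge c\sqrt{\Lambda/n}\,(\E G_+^2+\E G_-^2).
\end{equation}

\smallskip\noindent\emph{Improving a tail bound.}
We claim that there is an absolute $c_2>0$ with the following property.
Let $0\le z_0\le1/16$ and $\ln100\le\Lambda\le\sqrt n$. If
$\Pr(Z>z_0)\le e^{-\Lambda}$ at all levels up to $k$, then
\begin{equation}\label{eq:boost}
 a(z_0+2e^{-\Lambda})\le De^{-c_2n}
 \quad\text{at all levels up to }k-\beta_1n/4.
\end{equation}

Choose $z_1\in[\beta_1n,\beta_1n+1]$ so that $[z_0,z_1]$ divides into
intervals $J$ of length $\frac14$. Put $\Psi=\int_{z_0}^{z_1}e^za(z)\,dz$.
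For small $\beta_1$ we have $|X|\le De^{z_1}$, and consecutive $D_i$ differ
by a factor at most $1.1$. So~\eqref{eq:area} and~\eqref{eq:initial} give
$\Psi\le CD$ and $e^{z_1}a(z_1)\le De^{-\beta_1n}$. Also,
\begin{align*}
 \Psi&\le e^{z_1}a(z_1)
   +C\,\E\int_{z_0}^{z_1}\ind_{\{z<Z\}}(e^z-e^{z_0})D_z\,dz\\
 &\le De^{-\beta_1n}+C\sum_Je^uD_u\,\E G^2.
\end{align*}
Indeed, if $Z$ lies in the first interval, the integral is $O(DG^2)$. If
$Z$ is larger, geometric growth bounds it by a constant times the term for
the last interval wholly below $Z$.

Apply this bound to $\M_\pm$, and combine it with~\eqref{eq:gain}
and~\eqref{eq:hyper}. We obtain
\[
 \Psi\le\bigl(1-c\sqrt{\Lambda/n}\,\bigr)(\Psi_++\Psi_-)+De^{-\beta_1n}.
\]
Since $D=D_++D_-$, iteration over $i$ levels gives
$\Psi/D\le C\exp(-ci\sqrt{\Lambda/n})+ne^{-\beta_1n}$. With
$\zeta=e^{-\Lambda}$, we have $\Psi\ge\zeta a(z_0+\zeta)$ and
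$\Psi\ge cD\zeta^2\Pr(Z>z_0+\zeta)$. At the cost of $C\sqrt{\Lambda n}$
levels, both $a(z_0+\zeta)/D$ and $\Pr(Z>z_0+\zeta)$ are therefore at most
$e^{-2\Lambda}$. This step is valid whenever $z_0\le1$ and
$\ln100\le\Lambda\le\beta_1n/10$.

Repeat the step, doubling $\Lambda$ each time, until $\Lambda\ge c_2n$. The
total increase in $z_0$ is at most twice the first increase. The number of
levels used is $O(\sqrt{c_2}\,n)$, which is at most $\beta_1n/4$ for small
$c_2$. This proves~\eqref{eq:boost}.

\smallskip\noindent\emph{Completion of the proof.}
Apply~\eqref{eq:boost} to the first bound in~\eqref{eq:initial}, for each
code and its dual. At all levels up to $3\beta_1n/4$,
\begin{equation}\label{eq:tails}
 \E(\tau-p(\tfrac18))_++\E(p(-\tfrac18)-\tau)_+\le C\Delta e^{-c_2n}.
\end{equation}
Let $\tilde Z$ be the point of $J=[-\frac18,\frac18]$ nearest to $Z$, and
put
\[
 \Phi=\int_J\bigl(a(z)-|X|(\rho-p(z))_+\bigr)\,dz.
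\]
The integrand is $|X|\,\E(\tau-p(z))_+$ for $z>0$, and
$|X|\,\E(p(z)-\tau)_+$ for $z<0$. By~\eqref{eq:tails}, $\E p(\tilde Z)$ is
within $C\Delta e^{-c_2n}$ of $p(0)=\E\tau$. It follows that
\[
 cD\,\E\tilde Z^2\le\Phi\le CD(\Var\tilde Z+e^{-c_2n}).
\]
The term subtracted in $\Phi$ is additive under splitting.
So~\eqref{eq:gain} and~\eqref{eq:poincare} give
\[
 \Phi\le(1-cn^{-1/2})(\Phi_++\Phi_-)+De^{-c_2n}.
\]
Iterating over $\beta_1n/4$ levels gives $\E\tilde Z^2\le e^{-3\Lambda}$
with $\Lambda=c\sqrt n$, at all levels up to $\beta_1n/2$. Hence
$\Pr(Z>e^{-\Lambda})\le e^{-\Lambda}$ at those levels. A second
application of~\eqref{eq:boost} gives $a(3e^{-\Lambda})\le Ne^{-c_2n}$ at
level zero. This is the first assertion of Lemma~\ref{lem:window}, and the
second follows by duality.\qed

\section{Proof of Lemma~\ref{lem:sums}}\label{app:sums}

Write $r_j(P)$ for the binary rank of the degree-$j$ columns at the points
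of $P$. The \emph{degree-$j$ closure} of $P$ is the set of points whose
columns lie in their span. We use the fact that any $2^k$ points have rank
at least $m_{k,j}$ (Wei~\cite{Wei}; see also~\cite{BHL}).

Choose $L$ large, and put $\zeta=L^{-1/4}$, so that
$\sqrt\zeta\le\eps^2/10$. Then choose $\ell_0$ large. Give a sequence $P$
of $w$ distinct points the \emph{mass} $2^{-L\sum_{j=d-L}^dr_j(P)}$. This
is at least $2^{-L(L+1)w}$, and does not decrease under deletion of points
or projection. It suffices to show that the sequences with any given sum
have total mass at most $t_n^w$, where
\[
 t_n=2^{k+\ell_0+\eps(n-k)}.
\]
We use induction on $n+w$. The bound is trivial if $n\le k+\ell_0$. If
$w<2^d$, the sum determines the set, and there are at most $w!\le2^{kw}$
sequences. Assume that neither holds.

Project along a uniform non-zero direction. The number $q$ of points of
$P$ that share their image with another point has mean at most $2^{k-n}w$.
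So each $P$ has $q\le2^{k-n+1}w$ for at least half of the directions. It
suffices to fix a direction and bound the mass of these sequences by
$t_n^w/2$. By a linear change of variables, we project along $x_n$.

\smallskip\noindent\emph{Sequences with a large part of small rank.}
Call $P$ \emph{compressible} if it contains disjoint sets $S,S'$ with
$|S|\le\sqrt\zeta\,w$ and $|S'|\ge\eps w/10$, such that the image of $S'$
lies in the degree-$(d-L)$ closure of the image of $S$. This closure has
fewer than $2^k$ points, since $w<m_{k,d-L}$. Choose the positions, then
the points of $S$, then those of $S'$, and apply induction to the rest.
The compressible sequences have mass at most
\[
 3^w\max_{|S|,|S'|}2^{n|S|}\,2^{(k+1)|S'|}\,t_n^{w-|S|-|S'|}
 \le3^w2^{-(\ell_0-1)\eps w/10}\,t_n^w\le t_n^w/4.
\]

\smallskip\noindent\emph{The other sequences.}
First choose the positions and values of the $q$ colliding points. The
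remaining points form a sequence $P'$ with a prescribed sum. Its image
$\bar P$ consists of distinct points and also has a prescribed sum. By
induction, these choices, each counted with the mass of $\bar P$, total at
most
\[
 \sum_{q\le2^{k-n+1}w}\binom wq2^{nq}t_{n-1}^{w-q}\le2^{\eps w/4}t_{n-1}^w.
\]
It remains to choose the set $Y\subseteq\bar P$ on which $x_n=1$. Fix
$j\in[d-L,d-1]$ with $r_{j+1}(\bar P)-r_j(\bar P)\le w/L$. If
$r_{j+1}(P')>r_{j+1}(\bar P)+w/L$, then $P$ has at most $2^{-w}$ times the
mass of $\bar P$. Call the other possible sets $Y$ \emph{admissible}. We
show below that there are at most $2^{\eps w/2}$ of them. The total mass is
then at most $2^{\eps w/4}(1+2^{\eps w/2})t_{n-1}^w\le t_n^w/4$, since
$w\ge2^d$ is large. This will complete the induction.

Let $\mathcal R$ be $\RM(n-1,j)$ restricted to $\bar P$. For
$Y\subseteq\bar P$, put
\[
 \lambda(Y)=r_j(Y)+r_j(\bar P\setminus Y)-r_j(\bar P)
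 =\dim(\mathcal R+\ind_Y\mathcal R)-\dim\mathcal R.
\]
Then $\lambda(Y)\le2w/L$ for admissible $Y$. Also $\lambda(H)\le w/L$
whenever $H$ is the zero set in $\bar P$ of a linear function.

Let $\tau_x$ be the thresholds of $\mathcal R$, defined in
Subsection~\ref{app:thresholds}. We bound their variances by a nesting
argument of the kind used by Reeves and Pfister~\cite{RP} and Abbe and
Sandon~\cite{AS}. Let $\tau_x^H\ge\tau_x$ be the threshold computed within
whichever of $H$ and $\bar P\setminus H$ contains $x$. By~\eqref{eq:area},
$\sum_x\E(\tau_x^H-\tau_x)=\lambda(H)$. For a uniform linear function, a
given non-empty set of other points lies on the side of $x$ with
probability at most $1/2$. The Efron--Stein decomposition of $\tau_x$
therefore gives
\[
 \sum_x\Var\tau_x\le2\sum_x\E(\tau_x^H-\tau_x)^2\le2w/L.
\]

Put $s_x=\E\tau_x$ and $U=\{x:\ell_x<s_x\}$, and let $B$ be the greedy
basis. Then $\E|U\triangle B|\le w\sqrt{2/L}$. Both $|B\cap Y|$ and its
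mean $\sum_{x\in Y}s_x$ lie between $r_j(Y)-\lambda(Y)$ and $r_j(Y)$. Hence
\begin{equation}\label{eq:width}
 \E\max_{Y\text{ admissible}}\ \sum_{x\in Y}(\ind_U(x)-s_x)\le4\zeta^2w.
\end{equation}
Call $x$ \emph{low} if $s_x<\zeta$, \emph{high} if $s_x>1-\zeta$, and
\emph{middle} otherwise. We count the traces of $Y$ on these three classes.

There are fewer than $0.3\eps w$ low points. Indeed, each lies in the
degree-$j$ closure of $S=U_{2\zeta}$ with probability at least $1/2$. If
there were more, then
\[
 \E\bigl(|\text{closure of }S|-|S|/\sqrt\zeta\,\bigr)
 \ge0.15\eps w-2\sqrt\zeta\,w\ge\eps w/10,
\]
where the closure is taken within $\bar P$. Some choice of $S$ would then
make $P$ compressible.

Suppose the admissible sets shatter a set $S$ of middle points. Choose $Y$
as a function of $U\cap S$ alone, with $Y\cap S=U\cap S$. The sum
in~\eqref{eq:width} then has mean $\sum_{x\in S}s_x(1-s_x)\ge\zeta|S|/2$.
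So $|S|\le8\zeta w$. By the Sauer--Shelah lemma, there are at most
$e^{h(8\zeta)w}$ traces on the middle points.

Finally, $\Pr(x\in B)=s_x$, so some basis contains all but at most
$\zeta w$ of the high points. Since $j\le d-1$, the prescribed sum fixes
the sum of the degree-$j$ columns over $Y$. The part of $Y$ inside this
basis is therefore determined by the part outside it.

The number of admissible sets is thus at most
$2^{0.3\eps w}e^{h(8\zeta)w}2^{\zeta w}$. For large $L$ this is at most
$2^{\eps w/2}$, as required.\qed

\end{document}
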